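\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\medskip\noindent{\bf Proof.}\ \ }

\begin{document}

\title{Witting Pryms and Hodge classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abelian $9$-folds on which $\QQ(\sqrt{-3})$ acts with signature $(2,7)$ depend
on $14$ parameters. We show that each of them is isogenous to the Prym variety
of a Galois cover of the line with $17$ branch points, whose group is a finite
reflection group of rank four. We deduce that for every abelian variety $A$ of
signature $(2,q)$, with $2\leq q\leq 7$, the Weil classes on $A\times E^{q-2}$
are algebraic, where $E$ is the Fermat elliptic curve. The Hodge conjecture
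follows for all products of general members of these families with abelian
varieties of CM type.
\end{abstract}

\maketitle

Let $K$ be an imaginary quadratic field which acts on a complex abelian variety
$A$ with signature $(p,q)$, $1\leq p\leq q$, and let $E$ be an elliptic curve
with multiplication by $K$. Such $A$ have $pq$ moduli. The product
$A\times E^{q-p}$ is of Weil type, so it carries a two dimensional space of Hodge
classes of codimension $q$, the Weil classes \cite{We}. For $q\geq2$ and general
$A$ they are not polynomials in divisor classes. The case $p<q$ already occurs
in the classification of Hodge classes on $4$-folds \cite{MZ}. Whether Weil
classes are algebraic is a basic open case of the Hodge conjecture.

Our main result, Theorem \ref{main}, is that for $K=\QQ(\sqrt{-3})$
{\em these classes are algebraic for every $A$ with $p\leq 2$ and $q\leq 7$}.
There is no condition on the discriminant or on the endomorphisms of $A$. The
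largest case concerns cycles of codimension $7$ on a $14$-dimensional family of
abelian $14$-folds. In Theorem \ref{products} we obtain the Hodge conjecture, in
all codimensions, for products of general such $A$ with abelian varieties of CM
type. For the signatures $(2,5)$ and $(2,7)$, `general' only means
$End(A)\otimes\QQ=K$.

Few complete families have been treated before. Schoen \cite{S1}, \cite{S2} used
Prym varieties of cyclic covers to handle the signature $(2,2)$, and $(3,3)$ with
split hermitian form, for $\QQ(\sqrt{-3})$. Van Geemen and Verra \cite{vGV}
applied his cycles to a complete $6$-dimensional family of $8$-folds with
quaternion multiplication. Markman \cite{Ma} settled the split signature $(3,3)$
for all $K$, which implies the cases $p\leq2$, $q\leq 3$. Recent manuscripts of
OpenAI prove the Hodge conjecture for abelian varieties of CM type (\cite{O1},
see also \cite{Mi}) and for powers of Jacobians of very general abelian covers
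\cite{O2}. The latter include the complete families of signature $(1,q)$ of
Deligne and Mostow \cite{DM}. A proof announced for the split signature $(4,4)$
was withdrawn \cite{O3}. The signatures $(2,5)$, $(2,6)$ and $(2,7)$ lie beyond
that statement too: they lead to varieties of Weil type of dimension $10$, $12$
and $14$.

The plan is the one of \cite{vGV}: first show that a Prym map is dominant, then
use Schoen's cycles. We replace the quaternion group by a group generated by
complex reflections of order three, so that each branch point contributes one
parameter but only one dimension. Reflection groups were used for a similar
purpose in \cite{ADFIO}, where dominance is also proved by degeneration. In
section \ref{dominant} we let the branch points collide, which reduces the
problem to the independence of four hermitian forms in two variables. Our Pryms
do not come from cyclic covers, and in section \ref{determinants} we reach them
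by Brauer's induction theorem, as one does in the theory of local constants
\cite{De}.

We do not prove that Weil classes are algebraic in general. The varieties of
Weil type of dimension at least $10$ which occur here are products, and the
method is confined to one field and to bounded signature, see Remark \ref{limit}.

\section{Witting covers}

\subsection{Definitions.}\label{lattice}
From now on
$$
\zeta=e^{\pi i/3},\qquad \omega=\zeta^2,\qquad
\theta=\zeta-\zeta^{-1}=\omega-\omega^{-1}=\sqrt{-3},\qquad K=\QQ(\omega)\subset\CC.
$$
Hermitian forms are linear in the first variable. For a $K$-vector space $L$ we
write $L_\CC=L\otimes_K\CC$, and $\bar L_\CC$ is the conjugate space.

On $K^6$, with basis $r_a$ $(a\in\ZZ/6\ZZ)$, consider the hermitian form with
$$
\la r_a,r_a\ra=3,\qquad \la r_a,r_{a+1}\ra=-\theta,\qquad
\la r_{a+1},r_a\ra=\theta,
$$
all other products being zero. The vector $(\zeta^{ja})_a$ is an eigenvector of
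the Gram matrix with eigenvalue $3+\theta(\zeta^j-\zeta^{-j})$. For
$j=0,\ldots,5$ these numbers are $3,0,0,3,6,6$. So the quotient $L$ of $K^6$ by
the radical is positive definite of dimension $4$, and the relations in $L_\CC$
are
\begin{equation}\label{relations}
\sum_a(\alpha\zeta^a+\beta\zeta^{2a})\,r_a=0\qquad(\alpha,\beta\in\CC).
\end{equation}

Let $\Lambda\subset L$ be the $\ZZ[\omega]$-span of the $r_a$. A root is a vector
$v\in\Lambda$ with $\la v,v\ra=3$. All products in $\Lambda$ are divisible by
$\theta$, and $(\omega-1)\theta/3$ is a unit. Hence the reflection of order three
$$
s_v(u)=u+(\omega-1)\frac{\la u,v\ra}{3}\,v
$$
preserves $\Lambda$. The unitary group of $\Lambda$ is finite, since the form is
definite. (It is the symmetry group of the Witting polytope, number $32$ in
\cite{ST}. We only use its finiteness.)

\subsection{Lemma.}\label{roots}
Let $v_a=r_a$ for $a=1,2,3,4,6$, let $v_5=r_5+\zeta r_6$, and put
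$$
R=\{c\in\CC^6:\ \textstyle\sum c_av_a=0\}.
$$
\begin{enumerate}
\item The $v_a$ are roots which span $L$, and $\la v_{2i-1},v_{2i}\ra\neq0$ for
$i=1,2,3$.
\item The three maps $R\to\CC^2$, $c\mapsto(c_{2i-1},c_{2i})$, are isomorphisms.
\item The hermitian forms
$$
N_i(c)=\|c_{2i-1}v_{2i-1}+c_{2i}v_{2i}\|^2\quad(i=1,2,3),\qquad N_4(c)=|c_6|^2
$$
are a basis of the space of hermitian forms on $R$.
\end{enumerate}

\pf
We have $\la v_5,v_5\ra=6+\theta(\zeta-\bar\zeta)=3$ and
$\la v_5,v_6\ra=3\zeta-\theta\neq0$, which gives (1). By (\ref{relations}) the
elements of $R$ are given by
$$
c_a=\alpha\zeta^a+\beta\zeta^{2a}\quad(a\leq5),\qquad
c_6=\alpha+\beta-\zeta c_5=\zeta\beta,
$$
and (2) follows. Let $b=2i-1$. The vector $c_bv_b+c_{b+1}v_{b+1}$ is the sum of
the terms with index $b$ and $b+1$ in (\ref{relations}), also for $i=3$. In its
norm the coefficients of $|\alpha|^2$ and of $|\beta|^2$ are both $6+\theta^2=3$.
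The coefficient of $\beta\bar\alpha$ is
$$
\zeta^b(3+3\zeta-\theta\zeta^{-1}+\theta\zeta^2)=\zeta^b(1+\zeta),
$$
because $-\theta\zeta^{-1}=\theta\zeta^2=-(1+\zeta)$. Thus
$$
N_i=3(|\alpha|^2+|\beta|^2)+2\,{\rm Re}\big((1+\zeta)\zeta^{2i-1}\beta\bar\alpha\big)
\qquad(i=1,2,3).
$$
These three forms span the same space as $|\alpha|^2+|\beta|^2$,
${\rm Re}(\beta\bar\alpha)$ and ${\rm Im}(\beta\bar\alpha)$. As $N_4=|\beta|^2$,
we get (3).
\qed

\subsection{The covers.}\label{covers}
Let $s_a=s_{v_a}$ and let $G$ be the finite group generated by $s_1,\ldots,s_6$.
Choose distinct points $z_1,\ldots,z_6\in\CC$ and disjoint discs $\Delta_a$
centered at them. Let $\Delta_a'\subset\Delta_a$ be smaller concentric discs, and
let $\Omega\subset\PP^1$ be the complement of their closures. Consider the
$17$-dimensional polydisc
$$
\cB=(\Delta_1')^3\times\cdots\times(\Delta_5')^3\times(\Delta_6')^2,
$$
with coordinates $x=(x_{aj})$. We denote by $o$ its center, where $x_{aj}=z_a$,
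and by $\cB^\circ$ the connected open set where the $17$ points $x_{aj}$ are
distinct.

For $x\in\cB^\circ$ consider multivalued $L_\CC$-valued holomorphic functions on
$\PP^1-\{x_{aj}\}$ with the following monodromy. They have a single valued branch
on $\Omega$. Continuing it inside $\Delta_a$ once around $x_{aj}$ multiplies it
by $s_a^{-1}$, except at $x_{62}$, where the factor is $s_6^{-2}$. The product of
the factors in each disc is $s_a^{-3}=1$, so this defines a local system with
monodromy group $G$. It becomes trivial on a connected Galois cover
$$
C_x\longrightarrow\PP^1
$$
with group $G$, branched over the $x_{aj}$, and the functions above are the
$G$-equivariant $L_\CC$-valued functions on the unramified part of $C_x$. We call
$C_x$ a Witting cover. As $\cB^\circ$ is connected, any two of these curves are
related by a $G$-equivariant, orientation preserving homeomorphism.

\section{Witting Pryms}

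\subsection{Eisenstein type.}
An abelian variety $A$ is of Eisenstein type if it is given with a unital
embedding $K\subset End(A)\otimes\QQ$. Then
$$
H^1(A,\CC)=V_A\oplus\bar V_A,\qquad V_A\cong H^1(A,\QQ)\otimes_K\CC,
$$
where $k\in K$ acts on $V_A$ as multiplication by $k$. The signature of $A$ is
$(p,q)=(\dim V_A^{1,0},\dim V_A^{0,1})$, so $\dim A=p+q$. We write $\bar A$ for
$A$ with the conjugate action of $K$. It has signature $(q,p)$ and
$V_{\bar A}=\bar V_A$. We let $E=\CC/\ZZ[\omega]$, with the action of signature
$(1,0)$.

\subsection{Moduli.}
Any such $A$ has a polarization whose Rosati involution is complex conjugation on
$K$: average a polarization over the powers of $\omega$. It corresponds to a
hermitian form $h$ on the $K$-vector space $H=H^1(A,\QQ)$, such that $V_A^{1,0}$
is positive and $V_A^{0,1}$ is its negative orthogonal complement. Conversely,
given $(H,h)$ of signature $(p,q)$, each point of the $pq$-dimensional domain
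$$
\cD(H,h)=\{\mbox{positive $p$-dimensional subspaces of }H_\CC\}
$$
defines an abelian variety of Eisenstein type, up to $K$-linear isogeny
(cf.\ \cite{vG}, section 5).

\subsection{Lemma.}\label{dense}
Let $(H,h)$ have signature $(2,7)$. Every abelian variety of Eisenstein type of
signature $(2,7)$ occurs, up to $K$-linear isogeny, in every non-empty open
subset of $\cD(H,h)$.

\pf
Hermitian forms over $K$ are classified by their signature and their determinant
modulo norms \cite{La}. Multiplying a form of rank $9$ by $c\in\QQ_{>0}$
multiplies its determinant by $c$, modulo squares. So after rescaling the
polarization, the given variety defines a point of $\cD(H,h)$. Its translates
under the rational unitary group of $(H,h)$ define isogenous varieties. They are
dense, since this group is dense in $U(2,7)$, which acts transitively.
\qed

\subsection{The Prym variety.}
For $x\in\cB^\circ$ let $P_x$ be the quotient of $J(C_x)^8$, well defined up to
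isogeny, with
$$
H^1(P_x,\QQ)=\big(H^1(C_x,\QQ)\otimes_\QQ L\big)^G.
$$
We call it a Witting Prym. The field $K$ acts through $L$, and the cup product
together with the form on $L$ gives a hermitian form $h$ which is locally
constant in $x$. We have
$$
V_{P_x}=\big(H^1(C_x,\CC)\otimes L_\CC\big)^G,\qquad
\bar V_{P_x}=\big(H^1(C_x,\CC)\otimes\bar L_\CC\big)^G.
$$
The $(1,0)$-parts of these two spaces are
$$
U_x=\big(H^0(\Omega^1_{C_x})\otimes L_\CC\big)^G,\qquad
U_x'=\big(H^0(\Omega^1_{C_x})\otimes\bar L_\CC\big)^G,
$$
so the signature of $P_x$ is $(\dim U_x,\dim U'_x)$. We regard elements of $U_x$
and $U'_x$ as vector valued holomorphic $1$-forms on $\Omega$.

\subsection{Proposition.}\label{limitforms}
The Witting Pryms have signature $(2,7)$. The spaces $U_x$ and $U'_x$ extend to
holomorphic vector bundles of forms on $\Omega$ over a neighbourhood of $o$ in
$\cB$, with fibers
$$
U_o=\Big\{\sum_{a=1}^6\frac{c_a\,v_a}{z-z_a}\,dz:\ c\in R\Big\},
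$$
$$
U'_o=\Big\{\sum_{b=1}^6\frac{c'_b\,\bar v_b}{z-z_b}\,dz+
\sum_{b=1}^5\frac{d_b\,\bar v_b}{(z-z_b)^2}\,dz:\ c'\in\bar R,\ d\in\CC^5\Big\}.
$$

\pf
Put
$$
\phi_a=\prod_{j=1}^3(z-x_{aj})^{-1/3}\quad(a\leq5),\qquad
\phi_6=(z-x_{61})^{-1/3}(z-x_{62})^{-2/3},
$$
and $\psi_a=\phi_a^{-1}\prod_j(z-x_{aj})^{-1}$. On $\Omega$ we take the single
valued branch of $\phi_a$ which is asymptotic to $1/z$ at infinity. A form
$(z-x_{aj})^e\,dz$, with $e\in\frac13\ZZ$, is holomorphic on $C_x$ over $x_{aj}$
if and only if $e>-1$. Hence $U_x$ consists of the holomorphic $L_\CC$-valued
forms on $\Omega$ which on each annulus $\Omega\cap\Delta_a$ can be written as
$$
(u_a+f_a\phi_av_a)\,dz,\qquad
u_a:\Delta_a\to v_a^\perp,\quad f_a:\Delta_a\to\CC\quad\mbox{holomorphic}.
$$
These are the sections of a vector bundle $\cE_x$ of rank four on $\PP^1$, given
by transition functions on the annuli. In the same way $U'_x=H^0(\cE'_x)$, with
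$\bar v_a$ and $\psi_a$ in place of $v_a$ and $\phi_a$.

The transition functions are invertible and holomorphic for all $x\in\cB$, also
when branch points collide. At $x=o$ we have $\phi_a=(z-z_a)^{-1}$ for all $a$,
$\psi_a=(z-z_a)^{-2}$ for $a\leq5$, and $\psi_6=(z-z_6)^{-1}$. Taking polar parts
gives exact sequences
$$
0\to L_\CC\otimes\Omega^1_{\PP^1}\to\cE_o\to\CC^6\to0,\qquad
0\to\bar L_\CC\otimes\Omega^1_{\PP^1}\to\cE'_o\to\CC^{11}\to0.
$$
The connecting maps, to $L_\CC$ and $\bar L_\CC$, take the sum of the residues.
They are surjective since the $v_a$ span $L$. So $H^1(\cE_o)=H^1(\cE'_o)=0$, and
the spaces of sections are as stated, of dimension $2$ and $7$. By cohomology and
base change, $H^0(\cE_x)$ and $H^0(\cE'_x)$ form vector bundles near $o$.
Finally, the signature is constant on $\cB^\circ$.
\qed

\section{The Prym map is dominant}\label{dominant}

\subsection{}\label{codiff}
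Near a point $x\in\cB^\circ$ we trivialize $H=H^1(P_x,\QQ)$ and obtain the Prym
map $x\mapsto U_x$ with values in $\cD(H,h)$. The space $V_{P_x}/U_x$ is dual to
$U'_x$, so the cotangent space of $\cD(H,h)$ at $U_x$ is $U_x\otimes U'_x$. The
differential of the Prym map factors over the Kodaira--Spencer map
$$
T_x\cB\longrightarrow H^1(C_x,T_{C_x})^G\cong
H^1\big(\PP^1,T_{\PP^1}(-\textstyle\sum x_{aj})\big),
$$
which is surjective. By the usual formula for the differential of the period map
of curves, the transpose of the second factor is the multiplication map
$$
\mu_x:U_x\otimes U'_x\longrightarrow H^0\big(C_x,(\Omega^1_{C_x})^{\otimes2}\big)^G,
$$
in which the coefficients are contracted by $v\otimes\bar w\mapsto\la v,w\ra$.
Thus the Prym map is a submersion at $x$ if $\mu_x$ is injective.

We may view $\mu_x$ as a map to the quadratic differentials on $\Omega$. By
Proposition \ref{limitforms} it is then defined and holomorphic for all $x$ near
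$o$. If $\mu_o$ is injective, so is $\mu_x$ for $x$ close to $o$.

\subsection{Theorem.}\label{injective}
Fix distinct $w_1,w_2,w_3\in\CC$ and let $z_{2i-1}=w_i$, $z_{2i}=w_i+\epsilon$.
For all sufficiently small $\epsilon\neq0$ the map $\mu_o$ is injective.

\pf
Let $g_{ab}=\la v_a,v_b\ra$. By Proposition \ref{limitforms}, an element of
$U_o\otimes U'_o$ is a pair $(X,Y)$ of $6\times6$ matrices, where
$X\in R\otimes\bar R$, each column of $Y$ lies in $R$, and the last column of $Y$
is zero. Its image under $\mu_o$ is $Q(z)\,dz^2$ with
$$
Q(z)=\sum_{a,b}g_{ab}\left(\frac{X_{ab}}{(z-z_a)(z-z_b)}+
\frac{Y_{ab}}{(z-z_a)(z-z_b)^2}\right).
$$
Suppose that $Q=0$. The coefficients of $(z-z_b)^{-3}$ and $(z-z_b)^{-2}$ give
\begin{equation}\label{poles}
Y_{bb}=0,\qquad 3X_{bb}+\sum_{a\neq b}\frac{g_{ab}Y_{ab}}{z_b-z_a}=0.
\end{equation}
In particular $X_{66}=0$.

Let $b^*$ be the other index in the pair $\{2i-1,2i\}$ which contains $b$, and
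put $\delta_b=z_b-z_{b^*}=\pm\epsilon$. By Lemma \ref{roots}(2) there is a unique
vector in $R$ with coordinate $0$ at $b$ and $1$ at $b^*$. It does not depend on
$\epsilon$, and the $b$-th column of $Y$ is $Y_{b^*b}$ times this vector. So the
second equation in (\ref{poles}) reads
$$
3X_{bb}+Y_{b^*b}\big(g_{b^*b}/\delta_b+O(1)\big)=0.
$$
Here and below the implied constants depend only on the $v_a$ and the $w_i$.
Since $g_{b^*b}\neq0$, we get for small $\epsilon$
\begin{equation}\label{Y}
g_{b^*b}Y_{b^*b}=-3\,\delta_b\,X_{bb}\,\big(1+O(\epsilon)\big).
\end{equation}
This includes $b=6$, where both sides vanish. Hence $\|Y\|=O(\epsilon)\|X\|$, and
it is enough to prove that $X=0$.

The residue of $Q$ at $z_b$ is
$$
\frac{g_{bb^*}X_{bb^*}+g_{b^*b}X_{b^*b}}{\delta_b}+
\frac{g_{bb^*}Y_{bb^*}-g_{b^*b}Y_{b^*b}}{\delta_b^2}+O(\|X\|).
$$
It is zero. Multiply it by $\delta_b$ and use (\ref{Y}) for $b$ and for $b^*$,
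noting that $\delta_{b^*}=-\delta_b$. The result is
$$
g_{bb^*}X_{bb^*}+g_{b^*b}X_{b^*b}+3X_{b^*b^*}+3X_{bb}=O(\epsilon)\|X\|.
$$
A hermitian form on $R$ defines a linear form on $R\otimes\bar R$, and the left
hand side is precisely $N_i(X)$. Moreover $N_4(X)=X_{66}=0$. By Lemma
\ref{roots}(3), $N_1,\ldots,N_4$ are coordinates on $R\otimes\bar R$. Therefore
$\|X\|=O(\epsilon)\|X\|$, and $X=0$ if $\epsilon$ is small.
\qed

\subsection{Corollary.}\label{allprym}
Fix $z_1,\ldots,z_6$ as in Theorem \ref{injective}. Every abelian variety of
Eisenstein type of signature $(2,7)$ is $K$-linearly isogenous to $P_x$ for some
$x\in\cB^\circ$.

\pf
By section \ref{codiff} the image of the Prym map contains a non-empty open
subset of $\cD(H,h)$. Apply Lemma \ref{dense}.
\qed

\section{Determinants and Weil classes}\label{determinants}

\subsection{Definitions.}
A complex cohomology class is called algebraic if it is a $\CC$-linear
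combination of cycle classes. A rational class with this property is a
$\QQ$-linear combination of cycle classes.

Let $X$ be an abelian variety. A subspace $W\subset H^1(X,\CC)$ of dimension $n$
defines a line $\det W=\wedge^nW\subset H^n(X,\CC)$. For subspaces
$W_i\subset H^1(X_i,\CC)$, we always take $W_1\oplus W_2$ in
$H^1(X_1\times X_2,\CC)$.

An abelian variety $X$ of Eisenstein type is of Weil type if its signature is
$(n,n)$. Then $\det V_X\oplus\det\bar V_X$ has type $(n,n)$ and is defined over
$\QQ$. Its rational points are the Weil classes. They are algebraic if and only
if $\det V_X$ is, because complex conjugation preserves algebraic classes.

The second part of the next lemma is the cancellation argument of \cite{S2}.

\subsection{Lemma.}\label{cancel}
\begin{enumerate}
\item Let $f_i:X'\to X$ be homomorphisms and $\lambda_i\in\CC$. Suppose that
$u=\sum\lambda_if_i^*$ maps $W\subset H^1(X,\CC)$ isomorphically onto $W'$. If
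$\det W$ is algebraic, so is $\det W'$.
\item If two of $\det W_1$, $\det W_2$, $\det(W_1\oplus W_2)$ are algebraic, so
is the third.
\item If $W$ is the complexification of a rational sub-Hodge structure, then
$\det W$ is algebraic. Also $\det(V_E\oplus\bar V_E)$ is algebraic.
\end{enumerate}

\pf
(1) Let $w$ span $\det W$. The class $(\wedge^nu)(w)$ depends polynomially on the
$\lambda_i$. For integers $\lambda_i$ it is the pull-back of $w$ along
$\sum\lambda_if_i$, hence algebraic. As the algebraic classes form a linear
subspace, it is algebraic for all $\lambda_i$.

(2) Let $w_i$ span $\det W_i$, so $w_1\times w_2$ spans $\det(W_1\oplus W_2)$. It
is algebraic if $w_1$ and $w_2$ are. Suppose that $w_1\times w_2$ and $w_2$ are
algebraic. Numerical and homological equivalence agree on complex abelian
varieties \cite{Li}, so there is an algebraic class $y$ on $X_2$ with
$\int w_2\cup y=1$. Then $w_1=pr_{1*}\big(w_1\times(w_2\cup y)\big)$ is algebraic.

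(3) Such a $W$ is the $H^1$ of a quotient of $X$, and $\det W$ is spanned by the
pull-back of the class of a point. The last assertion follows from (1), applied
to $W=H^1(E,\CC)$, since the projectors onto $V_E$ and $\bar V_E$ lie in
$End(E)\otimes\CC$.
\qed

\subsection{Schoen's theorem.}\label{schoen}
We use the following result (\cite{S1}, Theorem 2.0, in the unramified case; see
also \cite{PZ}). Let a cyclic group $\Gamma$ of order $m>2$ act freely on a
smooth connected projective curve $D$, and let $\chi$ be a faithful character of
$\Gamma$. Then the determinant of the $\chi$-eigenspace of $H^1(J(D),\CC)$ is
algebraic.

\subsection{Proposition.}\label{brauer}
Let a finite group $G$ act faithfully on two smooth connected projective curves
$C$ and $C'$, which are related by a $G$-equivariant, orientation preserving
homeomorphism. For a complex representation $M$ of $G$ of dimension $d$, put
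$$
W(M)=\big(H^1(C,\CC)\otimes M\big)^G\oplus\big(H^1(C',\CC)\otimes M^*\big)^G,
$$
a subspace of $H^1(J(C)^d\times J(C')^d,\CC)$. Then $\det W(M)$ is algebraic.

\pf
By Lemma \ref{cancel}(1) the assertion does not depend on the choice of a basis
of $M$. By Brauer's theorem $M\oplus M_1\cong M_2$, where $M_1$ and $M_2$ are
sums of representations induced from one dimensional characters of subgroups.
Since $W$ is additive, Lemma \ref{cancel}(2) reduces us to the case in which $M$
is induced from a character $\chi^{-1}$ of a subgroup $G_1$.

Let $\Gamma=G_1/\ker\chi$, a cyclic group of order $m$. It acts faithfully on
$D=C/\ker\chi$ and on $D'=C'/\ker\chi$. We replace the action on $D'$ by its
composition with $\gamma\mapsto\gamma^{-1}$. By Frobenius reciprocity, $W(M)$ is
then the isomorphic image of the sum of $\chi$-eigenspaces
$$
W_\chi=H^1(D,\CC)_\chi\oplus H^1(D',\CC)_\chi
$$
under a map made of pull-backs and elements of $\CC[G]$. So it suffices to show
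that $\det W_\chi$ is algebraic. If $m\leq2$ this follows from Lemma
\ref{cancel}(3). If $m>2$ and $\Gamma$ acts freely, apply \ref{schoen} to $D$ and
to $D'$.

In the remaining case, glue each point of $D$ with non-trivial stabilizer to the
corresponding point of $D'$. This gives a connected nodal curve $D_0$ with an
action of $\Gamma$. The homeomorphism preserves rotation angles, and we inverted
the action on $D'$. Hence the stabilizer of a node acts on suitable coordinates
on the two branches by $(u,v)\mapsto(\xi u,\xi^{-1}v)$. Replacing $uv=0$ by
$uv=t$ at all nodes, equivariantly, we obtain a family of curves $D_t$ over a
disc. For $t\neq0$ the curve $D_t$ is smooth and connected, and $\Gamma$ acts
freely on it.

Orient the edges of the dual graph of $D_0$ from $D$ to $D'$. They span a
permutation representation of $\Gamma$ in which every edge has a non-trivial
stabilizer, so no faithful character occurs in it. Thus faithful characters occur
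neither in the cohomology of the graph nor in the span of the vanishing cycles.
The part of $H^1(D_t,\QQ)$ on which $\Gamma$ acts through faithful characters
therefore extends to a polarized variation of Hodge structure over the whole
disc. Its central fiber is the corresponding part of
$H^1(D,\QQ)\oplus H^1(D',\QQ)$.

This variation defines a smooth projective family of abelian varieties. The sum
of the determinants of the faithful eigenspaces is a flat subspace of their
cohomology, defined over $\QQ$. By \ref{schoen} it consists of algebraic classes
for $t\neq0$. The set of $t$ for which a flat rational class is algebraic is a
countable union of closed analytic subsets of the disc, because the relative
Chow variety has countably many components, each proper over the disc. One of
these subsets must be the whole disc. At $t=0$ we find that $\det W_\chi$ is
algebraic.
\qed

\subsection{Theorem.}\label{main}
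Let $A$ be any abelian variety of Eisenstein type of signature $(p,q)$, with
$p\leq2$ and $p\leq q\leq7$. Then the Weil classes on $A\times E^{q-p}$ are
algebraic.

\pf
The varieties
$$
A'=A\times E^{2-p}\times\bar E^{7-q}\qquad{\rm and}\qquad A''=E^2\times\bar E^7
$$
both have signature $(2,7)$. By Corollary \ref{allprym} they are $K$-linearly
isogenous to Witting Pryms $P_x$ and $P_y$ with $x,y\in\cB^\circ$. Apply
Proposition \ref{brauer} to $C_x$, $C_y$ and $M=L_\CC$. As
$L_\CC^*\cong\bar L_\CC$, it shows that $V_{P_x}\oplus\bar V_{P_y}$ has algebraic
determinant. By Lemma \ref{cancel}(1) the same holds for
$$
V_{A'}\oplus\bar V_{A''}\;\cong\;
\big(V_A\oplus V_E^{\,q-p}\big)\oplus\big(V_E\oplus\bar V_E\big)^{9-q}.
$$
By Lemma \ref{cancel}(2),(3) we may cancel the last summand. What remains is
$V_{A\times E^{q-p}}$.
\qed

\subsection{Corollary.}
Let $X=A_1\times\cdots\times A_r$ be of Weil type, where each $A_i$ or its
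conjugate is as in Theorem \ref{main}. Then the Weil classes on $X$ are
algebraic. For instance, this applies to the $28$-dimensional family of
$18$-folds $A_1\times A_2$ with factors of signature $(2,7)$ and $(7,2)$.

\pf
Let $(p_i,q_i)$ be the signature of $A_i$. By Theorem \ref{main} and Lemma
\ref{cancel}, each $V_{A_i}\oplus V_E^{\,q_i}\oplus\bar V_E^{\,p_i}$ has algebraic
determinant. Their sum is $V_X\oplus(V_E\oplus\bar V_E)^n$ with
$n=\sum p_i=\sum q_i$, and we cancel again.
\qed

\subsection{Corollary.}
For $A$ as in Theorem \ref{main}, the sub-Hodge structure
$\det V_A\oplus\det\bar V_A$ of $H^{p+q}(A)$, which has types $(p,q)$ and
$(q,p)$, is supported in codimension $p$, as the general Hodge conjecture
predicts.

\pf
Let $w$ span $\det V_A$. There is a non-zero class $e$ on $E^{q-p}$ such that
$w\times e$ is a combination of classes of $q$-dimensional subvarieties of
$A\times E^{q-p}$. Let $Z\subset A$ be the union of their projections. It has
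codimension at least $p$. Then $w\times e$ vanishes on $(A-Z)\times E^{q-p}$, so
$w$ and $\bar w$ vanish on $A-Z$.
\qed

\section{The Hodge conjecture for products}

\subsection{}
Let $A$ be of Eisenstein type. Its complex Hodge group $Hod(A)(\CC)$ lies in
$GL(V_A)$, which acts on $\bar V_A$ by the dual representation. We say that $A$
is {\em general} if $Hod(A)(\CC)$ contains $SL(V_A)$. If $p,q\geq1$, this holds
outside a countable union of proper analytic subsets of $\cD(H,h)$. By a theorem
of Ribet (\cite{Ri}, Theorem 3), it holds whenever $End(A)\otimes\QQ=K$ and
$p$, $q$ are coprime.

If $A$ is general, $p\geq1$ and $q\geq2$, then all divisor classes on
$A\times E^{q-p}$ are fixed by $GL(V_A)$. This group acts non-trivially on
$\det V_A$. So the Weil classes of Theorem \ref{main} are not polynomials in
divisor classes.

The next theorem uses the Hodge conjecture for complex abelian varieties of CM
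type (\cite{O1}, Theorem 1.1), and the last step of its proof follows \cite{O2}.
When $B$ is a product of elliptic curves, only the classical case of such
products is needed.

\subsection{Theorem.}\label{products}
Let $A_1,\ldots,A_r$ be general abelian varieties of Eisenstein type, of
signatures $(p_i,q_i)$ with $1\leq p_i\leq2\leq q_i\leq7$. Let $B$ be an abelian
variety of CM type. Then the Hodge conjecture holds, in every codimension, for
all powers of
$$
X=A_1\times\cdots\times A_r\times B.
$$

\pf
We may assume that the $A_i$ are pairwise non-isogenous. Put $V_i=V_{A_i}$ and
$n_i=\dim V_i\geq3$. Let $S$ be the derived group of $Hod(X)$. It acts trivially
on $H^1(B)$, and $S(\CC)$ maps onto each $SL(V_i)$. As $V_i$ and $\bar V_i$ are
non-isomorphic irreducible representations, $A_i$ is simple.

We claim that $S(\CC)=\prod SL(V_i)$. If not, Goursat's lemma for simple Lie
algebras gives $i\neq j$ such that $V_i$ is isomorphic to $V_j$ or to $\bar V_j$
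as a representation of $S$. Then
$$
T=Hom_S\big(H^1(A_i,\QQ),H^1(A_j,\QQ)\big)
$$
is a non-zero Hodge structure. The space $T\otimes\CC$ is a sum of lines
$Hom_S(W,W')$, with $W\in\{V_i,\bar V_i\}$ and $W'\in\{V_j,\bar V_j\}$, each of
which has a pure Hodge type. A generator of such a line is an isomorphism
$W\to W'$. Since both types $(1,0)$ and $(0,1)$ occur in $W$, its type must be
$(0,0)$. So $T$ consists of Hodge classes, and $A_i$ is isogenous to $A_j$, a
contradiction.

The Hodge classes on $X^n$ are invariant under $S$. By the first fundamental
theorem of invariant theory for special linear groups, the algebra of invariants
in $H^*(X^n,\CC)$ is generated by:
\begin{enumerate}
\item[(i)] the space $H^1(B^n,\CC)$;
\item[(ii)] the pairings between a copy of $V_i$ and a copy of $\bar V_i$;
\item[(iii)] the spaces
$\det V_i\otimes Sym^{n_i}\CC^n\subset\wedge^{n_i}(V_i\otimes\CC^n)$ and their
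conjugates.
\end{enumerate}
The classes in (ii) are fixed by $GL(V_i)$, hence by the Hodge group, so they are
combinations of divisor classes. The spaces in (iii) are spanned by the
pull-backs of $\det V_i$ and $\det\bar V_i$ along homomorphisms $A_i^n\to A_i$.
The Weil classes of Theorem \ref{main}, viewed as correspondences, show that
$\det V_i$ and $\det\bar V_i$ are images of classes on $E^{q_i-p_i}$ under
algebraic correspondences.

Taking products, we see that the invariants in $H^{2k}(X^n,\QQ)$ lie in the sum
of the images of finitely many maps
$$
H^{2l}(E^m\times B^n,\QQ)\longrightarrow H^{2k}(X^n,\QQ)
$$
induced by algebraic cycles. Polarizable Hodge structures are semisimple, so each
Hodge class in this sum is a sum of images of Hodge classes. These lie on the CM
abelian varieties $E^m\times B^n$, where they are algebraic.
\qed

\subsection{Remark.}\label{limit}
A cover of the line with $k$ branch points, whose local monodromies are
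reflections generating an irreducible subgroup of $GL(L)$, has $k-3$ moduli. Its
Prym variety has dimension $p+q=k-8$. So the Prym map can only be dominant if
$pq\leq p+q+5$. For $p=2$ this means $q\leq7$, and Corollary \ref{allprym} is the
case of equality. The signature $(2,8)$ has $16$ moduli and these covers have
$15$, so it requires a different construction.

\end{document}
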